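\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assumption}[thm]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathcal H}
\newcommand{\RR}{\mathcal R}
\newcommand{\NN}{\mathcal N}
\newcommand{\eps}{\epsilon}
\newcommand{\om}{\omega}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Growth of Sobolev norms in incommensurate traps]{Generic growth of Sobolev norms for the Gross--Pitaevskii equation in incommensurate traps}
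\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that generic solutions of the defocusing cubic Schr\"odinger equation on $\R^3$ are unbounded in $H^s$, for each $s>1$, in every axisymmetric harmonic trap with irrational aspect ratio. The same holds in a generic harmonic trap and in a generic asymptotically harmonic trap. The growth is caused by two weakly coupled Gaussians which exchange their kinetic energy far from the centre of the trap.
\end{abstract}

\maketitle

\section{Introduction and main results}

This paper shows that a trapped Bose gas, described by the three-dimensional Gross--Pitaevskii equation, generically has unbounded higher Sobolev norms. The equation is autonomous and defocusing, the data may be of any size, and the linear flow in the traps we consider is not periodic.\medskip

Bourgain~\cite{Bou} asked whether the defocusing cubic Schr\"odinger equation on $\T^2$ has a solution which is unbounded in $H^s$ for some $s>1$. Hani~\cite{Hani} proposed to show that such solutions are generic, by proving that the flow is strongly unstable near a dense set of data. Chen~\cite{Chen1} recently answered Bourgain's question, with special solutions built near the integrable one-dimensional flow. We carry out Hani's programme, in the whole phase space, for an equation confined by a potential.\medskip

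For $\om=(\om_1,\om_2,\om_3)\in(0,\infty)^3$, let
$$H=-\Delta+\om_1^2x_1^2+\om_2^2x_2^2+\om_3^2x_3^2 .$$
We study the equation
\begin{equation}\label{GP}
\left\{
\begin{aligned}
&i\partial_tu=Hu+W(x)u+|u|^2u,\qquad (t,x)\in\R\times\R^3,\\
&u(0,\cdot)=u_0\in\HH^s,
\end{aligned}
\right.
\end{equation}
where $\HH^s=\HH^s(\R^3)$ is the domain of $H^{s/2}$, with the norm
$$\|u\|_{\HH^s}=\|\la D\ra^su\|_{L^2}+\|\la x\ra^su\|_{L^2},\qquad D=-i\nabla,\quad \la x\ra=(1+|x|^2)^{1/2}.$$
The potential $W$, which may be zero, belongs to the Fr\'echet space
$$\mathcal W=\big\{W\in\mathcal C^\infty(\R^3;\R):\ \la x\ra^{|\alpha|-2}\partial^\alpha W(x)\to0\text{ as }|x|\to\infty,\ \text{for all }\alpha\big\},$$
with seminorms $\|\la x\ra^{|\alpha|-2}\partial^\alpha W\|_{L^\infty}$. For $s\ge1$, equation~\eqref{GP} has a unique solution $u\in\mathcal C(\R;\HH^s)$. It is bounded in $\HH^1$, by conservation of mass and energy.

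\begin{assumption}\label{ass}
The frequencies satisfy $\om_1/\om_2\in\Q$ and $\om_3/\om_1\notin\Q$, and $W\in\mathcal C_c^\infty(\R^3;\R)$.
\end{assumption}

Our main result is the following.

\begin{thm}\label{thm-main}
Let Assumption~\ref{ass} hold and let $s>1$. The set of $u_0\in\HH^s$ for which the solution of~\eqref{GP} satisfies
\begin{equation}\label{growth}
\limsup_{t\to+\infty}\|u(t)\|_{H^s(\R^3)}=\limsup_{t\to-\infty}\|u(t)\|_{H^s(\R^3)}=+\infty
\end{equation}
is a dense $G_\delta$ subset of $\HH^s$.
\end{thm}

The case $\om_1=\om_2$, $W=0$ is that of the usual cigar and pancake traps. Every irrational aspect ratio is allowed, with no Diophantine condition. The potential $W$ may be large, so that the equation need not have any spatial symmetry. The theorem implies that no bounded solution is orbitally stable in $\HH^s$ for $s>1$. This applies in particular to the ground states.\medskip

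The conclusion extends to traps which are generic in the sense of Baire.

\begin{thm}\label{thm-gen}
The conclusion of Theorem~\ref{thm-main} holds for all $s>1$ in each of the following cases:
\begin{enumerate}[$(i)$]
\item $W=0$, and $\om$ belongs to a certain dense $G_\delta$ subset of $(0,\infty)^3$;
\item $(\om,W)$ belongs to a certain dense $G_\delta$ subset of $(0,\infty)^3\times\mathcal W$.
\end{enumerate}
\end{thm}

Item $(i)$ includes a residual set of traps whose three frequencies are rationally independent. Our method does not reach a prescribed trap of this kind, and we do not treat three commensurate frequencies. The proof is by contradiction and gives no rate of growth.\medskip

Let us describe the argument. If bounded orbits were not exceptional, Baire's theorem would give a ball of $\HH^s$ whose orbits are uniformly bounded. We add to its centre a wave of $L^2$ norm of order $N^{-s}$. In the variables $(x_1,x_2)$, this wave has width $N^{-1}$ and lies at distance of order $N$ from the origin. It refocuses periodically, and almost all of its rays miss the bulk of the solution. Over the times of order $N^{2s}$ that we need, nothing is known about the rest of the solution except the assumed bound. We show that this bound is enough to identify the \emph{weak} limit of the rescaled solution: it solves a resonant system, which then inherits a uniform Sobolev bound. The main difficulty in this step is a possible concentration in the variable $x_3$. We exclude it by a local smoothing estimate along the focusing times, which uses the irrationality of $\om_3/\om_1$.

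We then show that the resonant system satisfies no such bound. Two Gaussians carried by distant eigenmodes in $x_3$ are weakly coupled. They keep their shape, and their parameters rotate like two point vortices in the hyperbolic plane. After half a turn, a Gaussian of arbitrarily small mass carries a fixed fraction of the kinetic energy.\medskip

We close this introduction with the earlier work on the subject. Arbitrarily large finite growth on $\T^2$ is due to Colliander, Keel, Staffilani, Takaoka and Tao~\cite{CKSTT}. Unbounded orbits were found by Hani~\cite{Hani} for truncated cubic nonlinearities, and by Hani, Pausader, Tzvetkov and Visciglia~\cite{HPTV} on $\R\times\T^2$. On $\T^2$, Chen~\cite{Chen1} obtains solutions whose $H^s$ norm tends to infinity, and he announces smooth solutions with the optimal growth exponent in~\cite{Chen2}. Generic unboundedness is known for the cubic Szeg\H{o} equation (G\'erard and Grellier~\cite{GG}) and for the two-dimensional Euler equation (Alazard and Said~\cite{AS}). With a harmonic potential, polynomial upper bounds are proved in~\cite{PTV,SZZ}. Growing solutions were constructed with the help of an additional time-dependent potential, by Faou and Rapha\"el~\cite{FR} for the linear equation and by Chabert~\cite{Chabert} for the cubic one. To our knowledge, no unbounded orbit was known for~\eqref{GP}.

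Our resonant system combines the continuous resonant equation of Faou, Germain and Hani~\cite{FGH,GHT} with the resonant system of the one-dimensional oscillator~\cite{Fennell}. The idea that two coupled components can drive each other along the orbit of a symmetry group which does not preserve the Sobolev norms appears in the work of Schwinte and Thomann~\cite{ST} on Lowest Landau Level equations. The nonlinear effect of repeated focusing in a harmonic trap was studied by Carles~\cite{Carles}. To follow the two Gaussians, we use their variational characterization together with moment identities, in the spirit of Bronski and Jerrard~\cite{BJ}.

\section{The resonant system}\label{Sect2}

From now on Assumption~\ref{ass} is in force, unless otherwise stated. After a scaling $u\mapsto\lambda u(\lambda^2t,\lambda x)$, we may suppose that
$$\om_1,\om_2\text{ are coprime positive integers},\qquad \om_3\notin\Q .$$
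We write $x=(y,z)\in\R^2\times\R$ and $H=H_y+H_z$. Let $(h_\ell)_{\ell\ge0}$ be the normalized Hermite functions and let $e_\ell(z)=\om_3^{1/4}h_\ell(\om_3^{1/2}z)$, so that $H_ze_\ell=\om_3(2\ell+1)e_\ell$. Any $w\in L^2(\R^3)$ is expanded as $w=\sum_\ell w_\ell(y)e_\ell(z)$.

The continuous resonant operator on $L^2(\R^2)$ is
$$T(f,g,h)=\int_\R e^{-i\sigma\Delta}\Big(e^{i\sigma\Delta}f\;\ov{e^{i\sigma\Delta}g}\;e^{i\sigma\Delta}h\Big)d\sigma .$$
We set $\gamma_{\ell_1\ell_2\ell_3\ell}=\int_\R e_{\ell_1}e_{\ell_2}e_{\ell_3}e_\ell\,dz$ and consider the system
\begin{equation}\label{RS}
i\partial_\tau w=\RR(w),\qquad \RR(w)_\ell=\sum_{\ell_1-\ell_2+\ell_3=\ell}\gamma_{\ell_1\ell_2\ell_3\ell}\,T(w_{\ell_1},w_{\ell_2},w_{\ell_3}).
\end{equation}
It is globally well-posed in $L^2(\R^3)$, see paragraph~\ref{para-gwp}.

\subsection{Statement of the results}
The first result says that the flow of~\eqref{RS} amplifies the transverse Sobolev norms by arbitrarily large factors.

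\begin{thm}\label{thm-infl}
Let $s>1$ and $K>0$. There exist a solution $w$ of~\eqref{RS} with $w(0)\in\mathscr S(\R^3)$ and a time $\tau>0$ such that
$$\|\la D_y\ra^sw(\tau)\|_{L^2}>K\|\la D_y\ra^sw(0)\|_{L^2}.$$
\end{thm}

The second result relates~\eqref{RS} to~\eqref{GP}. We use the spectral projectors $\Pi_{\le N}=\mathbf 1_{H\le N^2}$ and $\Pi_{>N}=1-\Pi_{\le N}$, and the unitary operator
$$S_N\psi(y,z)=N\psi\big(N(y-Ny_*),z\big),\qquad y_*=(1,1).$$
The same formula defines $S_N$ on functions of $y$ alone. Let $R\to\infty$ run through the denominators of the continued fraction convergents of $\om_3/2$, and set
\begin{equation}\label{NR}
N=R^{3/2}.
\end{equation}

\begin{thm}\label{thm-lim}
Let $s>1$. For $N$ as in~\eqref{NR}, let $u_N$ be solutions of~\eqref{GP} such that
\begin{equation}\label{bdd}
\sup_N\,\sup_{t\ge0}\|u_N(t)\|_{\HH^s}<\infty .
\end{equation}
Define
\begin{equation}\label{wN}
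w_N(\tau)=N^sS_N^{-1}\Pi_{>N}\,e^{itH}u_N(t),\qquad t=\frac\pi2N^{2s}\tau .
\end{equation}
If $w_N(0)\rightharpoonup\phi$ weakly in $L^2(\R^3)$, then $w_N(\tau)\rightharpoonup w(\tau)$ for all $\tau\ge0$, where $w$ is the solution of~\eqref{RS} with $w(0)=\phi$.
\end{thm}

No stability of $u_N$ is assumed here, and we do not claim that the convergence is strong.

\subsection{Plan of the paper}
The next paragraph collects the standard facts that we use. Theorem~\ref{thm-infl} is proved in Section~\ref{Sect3} and Theorem~\ref{thm-lim} in Section~\ref{Sect4}. The main results are deduced from them in Section~\ref{Sect5}. Appendix~\ref{app} contains a bilinear estimate and the asymptotics of three coupling coefficients.

\subsection{Notations and known facts}
The $L^2$ norm is written $\|\cdot\|$, and the scalar product $\la\cdot,\cdot\ra$ is linear in its first argument. We write $O(N^{-\infty})$ for a quantity which is $O(N^{-k})$ for all $k$. The norms $\|u\|_{\HH^s}$ and $\|H^{s/2}u\|$ are equivalent, and the same is true with $H+W+C$ in place of $H$, for $W\in\mathcal W$ and $C$ large~\cite[Lemma~2.4]{YZ}. We have
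\begin{equation}\label{heis}
e^{itH}x_je^{-itH}=\cos(2\om_jt)\,x_j+\om_j^{-1}\sin(2\om_jt)\,D_j .
\end{equation}
By Mehler's formula and~\cite{KT}, harmonic oscillators satisfy the usual Strichartz estimates on bounded time intervals $I$. Expanding in the basis $(e_\ell)$ and using Minkowski's inequality, we get from the two-dimensional estimates
\begin{equation}\label{stri}
\|e^{-itH}f\|_{L^q_t(I)L^r_yL^2_z}\lesssim\|f\|,\qquad (q,r)=(4,4)\text{ or }(3,6).
\end{equation}
The same bounds hold for $e^{it\Delta_y}$ with $I=\R$.

For any $\om$, any $W\in\mathcal W$ and any $u_0\in\HH^1$, equation~\eqref{GP} has a global solution with conserved mass and energy. It is unique in $L^\infty_{loc}(\R;\HH^1)$, and its norm in $L^{8/3}(I;W^{1,4})$ is bounded in terms of $|I|$ and $\|u_0\|_{\HH^1}$. For these facts see~\cite[Section~9.2]{Caz}. Since $W^{1,4}(\R^3)\subset L^\infty$, the tame estimate
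\begin{equation}\label{tame}
\big\||u|^2u\big\|_{\HH^s}\lesssim\|u\|_{L^\infty}^2\|u\|_{\HH^s}
\end{equation}
and Gr\"onwall's lemma propagate the $\HH^s$ regularity. When $W\in\mathcal C_c^\infty$, we set
$$v(t)=e^{itH}u(t),\qquad \NN(u)=Wu+|u|^2u,\qquad\text{so that}\quad i\partial_tv=e^{itH}\NN(u).$$
Then for $s\ge1$ and $t_0\in I$,
\begin{equation}\label{BV}
\|v\|_{L^\infty(I;\HH^s)}+\|\partial_tv\|_{L^1(I;\HH^s)}\le C\big(s,|I|,\|u_0\|_{\HH^1}\big)\|u(t_0)\|_{\HH^s}.
\end{equation}
The formula
\begin{equation}\label{transfer}
u(t)=e^{-itH}v(t_0)+\int_{t_0}^te^{-itH}\partial_tv(t')\,dt'
\end{equation}
and Minkowski's inequality therefore transfer space-time estimates from linear solutions to $u$ and to its spectral projections.

Finally, we use the sharp Strichartz inequality of Foschi~\cite{Foschi} and Hundertmark and Zharnitsky~\cite{HZ}:
\begin{equation}\label{sharp}
Q(g):=\|e^{i\sigma\Delta}g\|_{L^4(\R\times\R^2)}^4\le\frac14\|g\|^4 .
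\end{equation}
For $g\ne0$, equality holds if and only if $g(y)=ce^{-\zeta|y|^2+b\cdot y}$ with $c\in\C$, $b\in\C^2$ and $\Re\zeta>0$.

\section{Study of the resonant system}\label{Sect3}

\subsection{Global existence and symmetries}\label{para-gwp}
The map $\RR$ is the restriction to the diagonal of the trilinear operator given by
$$\la\RR(w^1,w^2,w^3),w^4\ra=\frac{\om_3}\pi\int_0^{\pi/\om_3}\!\!\int_\R\int_{\R^3}U^1\ov{U^2}U^3\ov{U^4}\,dx\,d\sigma\,d\theta,\qquad U^j=e^{-i\theta H_z}e^{i\sigma\Delta_y}w^j.$$
The one-dimensional Strichartz estimate in $(\theta,z)$, followed by~\eqref{stri} for $e^{i\sigma\Delta_y}$, gives $\|U^j\|_{L^4}\lesssim\|w^j\|$. Hence this operator is bounded on $L^2(\R^3)$, and~\eqref{RS} is an ordinary differential equation in this space. The norm $\|w\|$ is conserved, so the solutions are global. If $w$ is a solution, so is $\lambda w(\lambda^2\tau)$ for $\lambda>0$.

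The operator $T$ commutes with translations, with rotations and with $e^{i\theta\Delta}$. It also commutes with the unitary Fourier transform~\cite{FGH}, as one sees from the identity
$$e^{i\sigma\Delta}f(y)=\frac{e^{i|y|^2/(4\sigma)}}{2i\sigma}\big(e^{-i\Delta/(4\sigma)}\widehat f\,\big)\Big(\frac y{2\sigma}\Big)$$
and the change of variable $\sigma\mapsto-1/(4\sigma)$. Thus~\eqref{RS} is invariant under the Fourier transform in~$y$. For $Y=D_j$, and then for $Y=y_j$ by Fourier transform, we have
\begin{equation}\label{leib}
YT(f,g,h)=T(Yf,g,h)-T(f,Yg,h)+T(f,g,Yh).
\end{equation}
It follows that $T$ is bounded on $\HH^1(\R^2)$ and that $\RR$ is bounded on $\Sigma=L^2\big(\R_z;\HH^1(\R^2_y)\big)$.

\subsection{The interaction of two Gaussians}
To $g\in\HH^1(\R^2)$ of mass $m=\|g\|^2>0$ we attach the positive quadratic polynomial
$$p(\theta)=m^{-1}\|ye^{i\theta\Delta}g\|^2=m^{-1}\|Y_\theta g\|^2,\qquad Y_\theta=y+2\theta D,$$
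which we call its variance. For $g_1,g_2\in\HH^1(\R^2)$ we set
$$B_\theta(g_1,g_2)=2\Im\big\la Y_\theta T(g_1,g_1,g_2),Y_\theta g_2\big\ra .$$
This is a continuous function on $\HH^1\times\HH^1$, bounded on bounded sets.

\begin{lem}\label{lem-B}
\begin{enumerate}[$(i)$]
\item For all $g\in\HH^1(\R^2)$, we have $B_\theta(g,g)=0$.
\item Let $g_j=c_je^{-\zeta_j|y|^2}$, with $\Re\zeta_j>0$, have mass $m_j$ and variance $p_j$. Write $p_1+p_2=q_0+q_1\theta+q_2\theta^2$ and $d=4q_0q_2-q_1^2>0$. Then
$$B_\theta(g_1,g_2)=16\,m_1m_2\,d^{-3/2}\,(p_1'p_2-p_1p_2')(\theta).$$
\end{enumerate}
\end{lem}

\begin{proof}
$(i)$ For $g\in\mathscr S$, differentiating $Q(e^{i\theta\Delta}g)=Q(g)$ gives $\Im\la\nabla T(g,g,g),\nabla g\ra=0$. By Fourier transform, $B_0(g,g)=0$. We replace $g$ by $e^{i\theta\Delta}g$ and conclude by density.

$(ii)$ Let $u_j=e^{i\sigma\Delta}g_j$ and $U_j=e^{i\sigma\Delta}Y_\theta g_j=(y+2(\theta-\sigma)D)u_j$. By~\eqref{leib},
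$$B_\theta(g_1,g_2)=4\int_\R\int_{\R^2}\Im(\ov{u_1}U_1)\cdot\Re(\ov{u_2}U_2)\,dy\,d\sigma .$$
Each $u_j(\sigma)$ is a radial Gaussian. The definition of $p_j$ and the virial identity give
$$|u_j|^2=\frac{m_j}{\pi p_j(\sigma)}e^{-|y|^2/p_j(\sigma)},\qquad \Im(\ov{u_j}\nabla u_j)=\frac{p_j'(\sigma)}{4p_j(\sigma)}\,y\,|u_j|^2 .$$
Therefore
$$\Im(\ov{u_1}U_1)=-(\theta-\sigma)\nabla|u_1|^2,\qquad \Re(\ov{u_2}U_2)=\Big(1+(\theta-\sigma)\frac{p_2'(\sigma)}{2p_2(\sigma)}\Big)y\,|u_2|^2 .$$
Let $q=p_1+p_2$. A Gaussian integration yields
$$\int_{\R^2}\big(y\cdot\nabla|u_1|^2\big)|u_2|^2dy=-\frac{2m_1m_2\,p_2(\sigma)}{\pi q(\sigma)^2}.$$
Since $p_2$ is quadratic, $2p_2(\sigma)+(\theta-\sigma)p_2'(\sigma)=2p_2(\theta)+(\sigma-\theta)p_2'(\theta)$. We obtain
$$B_\theta(g_1,g_2)=-\frac{4m_1m_2}\pi\int_\R\frac{2p_2(\theta)(\sigma-\theta)+p_2'(\theta)(\sigma-\theta)^2}{q(\sigma)^2}\,d\sigma .$$
Differentiating $\int_\R q^{-1}=2\pi d^{-1/2}$ with respect to the Taylor coefficients of $q$ at $\theta$, we find
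$$\int_\R\frac{\sigma-\theta}{q(\sigma)^2}\,d\sigma=-2\pi d^{-3/2}q'(\theta),\qquad \int_\R\frac{(\sigma-\theta)^2}{q(\sigma)^2}\,d\sigma=4\pi d^{-3/2}q(\theta).$$
The result follows, because $q'p_2-qp_2'=p_1'p_2-p_1p_2'$.
\end{proof}

\subsection{Growth of Sobolev norms: proof of Theorem~\ref{thm-infl}}
Suppose on the contrary that
\begin{equation}\label{contra}
\|\la D_y\ra^sw(\tau)\|\le K\|\la D_y\ra^sw(0)\|
\end{equation}
for all Schwartz data and all $\tau>0$. By Fourier invariance, the same bound holds with $\la y\ra^s$ in place of $\la D_y\ra^s$.

Let $G_\lambda(y)=(\pi\lambda)^{-1/2}e^{-|y|^2/(2\lambda)}$, which has mass $1$ and variance $\lambda+4\theta^2/\lambda$. Fix $\lambda\ge2$ and set
$$m_1=1,\qquad m_2=\frac{3}{2(\lambda-\lambda^{-1})}\le1 .$$
For a large integer $L$, let $w^L$ be the solution of~\eqref{RS} with
$$w^L(0)=G_{1/2}(y)\,e_0(z)+\sqrt{m_2}\,G_\lambda(y)\,e_L(z).$$
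Then $\|\la D_y\ra^sw^L(0)\|\le C_s$, where $C_s$ does not depend on $\lambda$ or $L$. For fixed $\lambda$, our hypothesis shows that $w^L(\tau)$ is bounded in $L^2(\R_z;\HH^s(\R^2))$, uniformly in $L$ and $\tau\ge0$. We now let $L\to\infty$.\medskip

$\bullet$ \emph{Reduction to two components.} Let $\beta=\gamma_{00LL}$, $\kappa_1=\gamma_{0000}/(2\beta)$ and $\kappa_2=\gamma_{LLLL}/(2\beta)$. By Lemma~\ref{lem-herm}, we have $\beta\sim cL^{-1/2}$ and $\kappa_1,\kappa_2\to\infty$. In the time variable $r=2\beta\tau$, let $(g_1,g_2)=(g_1^L,g_2^L)$ solve
\begin{equation}\label{two}
\left\{
\begin{aligned}
&i\partial_rg_1=\kappa_1T(g_1,g_1,g_1)+T(g_2,g_2,g_1),\qquad g_1(0)=G_{1/2},\\
&i\partial_rg_2=\kappa_2T(g_2,g_2,g_2)+T(g_1,g_1,g_2),\qquad g_2(0)=\sqrt{m_2}\,G_\lambda .
\end{aligned}
\right.
\end{equation}
The masses $\|g_j\|^2=m_j$ are conserved. The solution is radial, and it is global in $\HH^1$ by~\eqref{leib}. The function $\wt w=g_1e_0+g_2e_L$ solves~\eqref{RS} up to the single term $\gamma_{L,0,L,2L}\,T(g_2,g_1,g_2)e_{2L}$, whose coefficient is $O(2^{-L})$ by Lemma~\ref{lem-herm}. Since $\RR$ is bounded on $\Sigma$, Gr\"onwall's lemma gives
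$$\|w^L(\tau)-\wt w(\tau)\|_\Sigma\le C2^{-L}e^{C\tau}$$
as long as the left side is at most $1$, with $C$ independent of $L$. A bounded interval in $r$ corresponds to $\tau=O(L^{1/2})$. Hence
\begin{equation}\label{close}
\|w^L-\wt w\|_\Sigma\longrightarrow0,\qquad\text{locally uniformly in }r\ge0 .
\end{equation}
The embedding $\HH^s\subset\HH^1$ is compact. So for each $r$, the sequences $(g_j^L(r))_L$ are relatively compact in $\HH^1(\R^2)$.\medskip

$\bullet$ \emph{The components remain Gaussian.} The system~\eqref{two} conserves its Hamiltonian
$$\kappa_1Q(g_1)+\kappa_2Q(g_2)+2\int_\R\int_{\R^2}|e^{i\sigma\Delta}g_1|^2|e^{i\sigma\Delta}g_2|^2dy\,d\sigma .$$
The last term lies between $0$ and $m_1m_2/2$, and both initial data are extremal in~\eqref{sharp}. Consequently
$$0\le\frac{m_j^2}4-Q\big(g_j^L(r)\big)\le\frac{m_1m_2}{2\kappa_j}\longrightarrow0 .$$
Every limit point of $(g_j^L(r))_L$ in $\HH^1$ is thus a radial extremizer of~\eqref{sharp}. It has the form $ce^{-\zeta|y|^2}$, and its mass is $m_j$.\medskip

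$\bullet$ \emph{Motion of the variances.} Let $p_j^L(r)$ be the variance of $g_j^L(r)$. By Lemma~\ref{lem-B}$(i)$, the large coefficients $\kappa_j$ drop out of its evolution:
$$m_2\,\partial_rp_2^L(\theta)=B_\theta(g_1^L,g_2^L),\qquad m_1\,\partial_rp_1^L(\theta)=B_\theta(g_2^L,g_1^L).$$
Along a subsequence, the coefficients of $p_j^L$ therefore converge locally uniformly in $r$. Let $p_j$ be the limit. For each $r$, all limit points of $g_j^L(r)$ are radial Gaussians of variance $p_j(r)$. Lemma~\ref{lem-B}$(ii)$ and dominated convergence give
$$m_2\,\partial_rp_2=-m_1\,\partial_rp_1=16\,m_1m_2\,d^{-3/2}(p_1'p_2-p_1p_2'),$$
where primes denote derivatives in $\theta$. Hence $P=m_1p_1+m_2p_2$ does not depend on $r$, and
\begin{equation}\label{rot}
\partial_rp_2=16\,d^{-3/2}(P'p_2-Pp_2').
\end{equation}
By the choice of $m_2$, we have $P=P_0(1+4\theta^2)$ with $P_0=\frac12+m_2\lambda=2+m_2/\lambda$. Since $0<p_1+p_2\le P/m_2$, the positive continuous function $d(r)$ is bounded. Write $p_2=\mu+2\eta\theta+4\nu\theta^2$. Then~\eqref{rot} becomes
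$$\partial_r(\mu+\nu)=0,\qquad \partial_r(\mu-\nu+i\eta)=64\,iP_0\,d^{-3/2}\,(\mu-\nu+i\eta).$$
This is a rotation whose angular speed is bounded from below. Initially $(\mu,\eta,\nu)=(\lambda,0,\lambda^{-1})$. After half a turn, at some time $r_*>0$, we have $\nu=\lambda$.\medskip

$\bullet$ \emph{Conclusion.} Let $f^L$ be the component of $w^L$ on $e_L$ at the time $\tau=r_*/(2\beta)$. By~\eqref{close}, along our subsequence, $\|f^L\|^2\to m_2$ and $\|\nabla f^L\|^2\to m_2\lambda$. H\"older's inequality and~\eqref{contra} give
$$K^2C_s^2\ge\big\||D|^sf^L\big\|^2\ge\|\nabla f^L\|^{2s}\|f^L\|^{2-2s}\longrightarrow m_2\lambda^s\ge\frac32\lambda^{s-1}.$$
This is false for large $\lambda$, and the theorem is proved.\qed

\section{Derivation of the resonant system}\label{Sect4}

We prove four preliminary lemmas, and then Theorem~\ref{thm-lim}.

\subsection{Nonlinear smoothing}
The high frequencies of any solution follow the linear flow, with a gain of almost one derivative.

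\begin{lem}\label{lem-smooth}
Let $s\ge1$, let $u$ solve~\eqref{GP} and let $v=e^{itH}u$. For $t,t_0$ in a bounded interval $I$ and any $N\ge1$,
$$\big\|\Pi_{>N}\big(v(t)-v(t_0)\big)\big\|\le C\big(s,|I|,\|u_0\|_{\HH^1}\big)\,N^{-s-9/10}\,\|u(t_0)\|_{\HH^s}.$$
\end{lem}

\begin{proof}
By duality, it suffices to bound $\int_I|\la\NN(u),F\ra|\,dt$, where $F=e^{-itH}f$, $f=\Pi_{>N}f$ and $\|f\|=1$. Let $N'=N^{1-\eps}$, $u^\flat=\Pi_{\le N'}u$ and $u^\sharp=u-u^\flat$.

We have $\|u^\flat\|_{L^\infty}^2\lesssim\|u^\flat\|_{H^1}\|u^\flat\|_{H^2}\lesssim N'$. By~\eqref{tame}, for every $k$,
$$|\la\NN(u^\flat),F\ra|\lesssim N^{-k}\|\NN(u^\flat)\|_{\HH^k}\lesssim N^{-k}(N')^{k+1}\|u_0\| .$$
This term is $O(N^{-\infty})\|u_0\|$. Next, let $b_0$ be the linear evolution of the ground state of $H$. As $W$ has compact support, $|W|\lesssim|b_0|^2$, and so
$$|\NN(u)-\NN(u^\flat)|\lesssim\big(|b_0|^2+|u^\flat|^2+|u^\sharp|^2\big)|u^\sharp| .$$
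For $b\in\{b_0,u^\flat,u^\sharp\}$, Lemma~\ref{lem-bil} together with~\eqref{BV} and~\eqref{transfer} gives
$$\int_I\int_{\R^3}|b|^2|u^\sharp||F|\le\|bu^\sharp\|_{L^2_{t,x}}\|bF\|_{L^2_{t,x}}\lesssim(N')^{-s-1+2\eps}\|u(t_0)\|_{\HH^s}.$$
It remains to choose $\eps$ small.
\end{proof}

\subsection{Waves which avoid the centre of the trap}
For $\xi\in\R^2$, let $A(t,\xi)\in\R^2$ have the components
$$A_j(t,\xi)=\cos(2\om_jt)+\om_j^{-1}\sin(2\om_jt)\,\xi_j .$$
Let $\Gamma$ be the set of $\xi$ such that $A(t,\xi)=0$ for some $t$. It is closed, since $A$ is $\pi$-periodic in $t$. It has measure zero, since it lies on the curve $\xi_j=-\om_j\cot(2\om_jt)$. Hence the space
$$\mathcal D=\big\{\varphi:\ \widehat\varphi\in\mathcal C_c^\infty(\R^2\setminus\Gamma)\big\}$$
is dense in $L^2(\R^2)$.

\begin{lem}\label{lem-avoid}
Let $\varphi\in\mathcal D$. There exists $c\in(0,1)$ such that, as $N\to\infty$,
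$$\sup_{t\in\R}\big\|\mathbf 1_{|y|\le8cN}\,e^{-itH_y}S_N\varphi\big\|=O(N^{-\infty}),\qquad \big\|\mathbf 1_{|y|\ge8cN}\,\Pi_{\le cN}\big\|_{L^2\to L^2}=O(N^{-\infty}).$$
\end{lem}

\begin{proof}
Choose $c$ such that $|A|\ge20c$ on $\R\times\operatorname{supp}\widehat\varphi$. Let $\chi\in\mathcal C_c^\infty(\{|y|<10c\})$ be equal to $1$ for $|y|\le8c$. Set $h=N^{-2}$, $c_j=\cos(2\om_jt)$ and $s_j=\om_j^{-1}\sin(2\om_jt)$. By~\eqref{heis},
$$X_j:=S_N^{-1}e^{itH_y}\,\frac{y_j}N\,e^{-itH_y}S_N=A_j(t,D)+hc_jy_j .$$
We must estimate $\chi(X)\varphi=(2\pi)^{-1}\int\widehat\chi(\theta)e^{i\theta\cdot X}\varphi\,d\theta$. Its Fourier transform is
$$\frac1{2\pi}\int_{\R^2}\widehat\chi(\theta)\,e^{i\theta\cdot A(t,\xi)}\Big[e^{-\frac{ih}2\sum_jc_js_j\theta_j^2}\,\widehat\varphi(\xi_1-hc_1\theta_1,\xi_2-hc_2\theta_2)\Big]d\theta .$$
Expand the bracket in powers of $h$. The remainder of order $k$ is $O(h^k\la\theta\ra^{2k})$ in $L^2_\xi$, uniformly in $t$. Each coefficient is a sum of derivatives of $\widehat\varphi(\xi)$ multiplied by polynomials in $\theta$. After integration, it gives terms $(\partial^\alpha\chi)(A(t,\xi))\,\partial^{\alpha'}\widehat\varphi(\xi)$, which vanish identically. This proves the first bound.

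Multiplication by $y_j$ maps the range of $\mathbf 1_{H\le E}$ into that of $\mathbf 1_{H\le E+2\om_j}$, with norm at most $E^{1/2}$. For $k=\lfloor N\rfloor$ and $N$ large, we get
$$\|y_j^k\,\Pi_{\le cN}\|_{L^2\to L^2}\le(c^2N^2+2k\om_j)^{k/2}\le(2cN)^k .$$
If $|y|\ge8cN$, then $|y_j|\ge4cN$ for some $j$. So the second norm is at most $2^{1-k}$.
\end{proof}

\subsection{Local smoothing along the focusing times}
The transverse flow refocuses at the times $k\pi/2$. From one of these times to the next, the axial flow acts by
$$Z=e^{-i\frac\pi2H_z}.$$
The next lemma shows that a function of $z$ cannot be concentrated near the origin at most of these times. We set $\rho(z)=\la z\ra^{-2}$.

\begin{lem}\label{lem-sample}
Let $R$ be the denominator of a convergent of $\om_3/2$. Let $J\ge0$, and let $f\in\HH^1(\R)$ be orthogonal to $e_\ell$ for $\ell<J$. Then, uniformly in $R$ and $J$,
$$\Big(\frac1R\sum_{k=0}^{R-1}\int_\R\rho\,|Z^kf|^3dz\Big)^{1/3}\lesssim\la J\ra^{-1/12}\|f\|+R^{-1/3}\|f\|^{5/6}\|H_z^{1/2}f\|^{1/6}.$$
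\end{lem}

\begin{proof}
Write $f=\sum f_\Lambda$, where $\Lambda\ge1$ is dyadic and $f_\Lambda$ contains the modes $\Lambda^2\le\ell+1<4\Lambda^2$. Set $F(\theta)=e^{-i\theta H_z}f_\Lambda$ and $a(\theta)=\int\rho|F(\theta)|^2dz$. The function $a$ has period $\pi/\om_3$.

The classical bound $|h_\ell(z)|\lesssim\la\ell\ra^{-1/4}$ for $|z|\le\ell^{1/2}$ gives $\int\rho\,e_\ell^2\lesssim\la\ell\ra^{-1/2}$. Since $e_\ell'$ is a combination of $e_{\ell\pm1}$ with coefficients $O(\la\ell\ra^{1/2})$, we also have $\int\rho\,(e_\ell')^2\lesssim\la\ell\ra^{1/2}$. By orthogonality in $\theta$, the integrals over one period satisfy
$$\int a\,d\theta\lesssim\Lambda^{-1}\|f_\Lambda\|^2,\qquad \iint\rho\,|\partial_zF|^2dz\,d\theta\lesssim\Lambda\|f_\Lambda\|^2 .$$
Moreover $a'=2\int\rho'\,\Im(\ov F\partial_zF)\,dz$ and $|\rho'|\le\rho$, so that $\int|a'|\,d\theta\lesssim\|f_\Lambda\|^2$.

By the best approximation property of convergents, $\operatorname{dist}(k\om_3/2,\mathbb Z)\ge1/(2R)$ for $0<k<R$. The points $k\pi/2$, $0\le k<R$, are thus $\pi/(2\om_3R)$-separated modulo $\pi/\om_3$. As in Gallagher's proof of the large sieve~\cite{Gal}, we compare the value of $a$ at each point with its mean over a surrounding arc of that length. This gives
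$$\sum_{k=0}^{R-1}a(k\pi/2)\lesssim R\int a\,d\theta+\int|a'|\,d\theta\lesssim(R\Lambda^{-1}+1)\|f_\Lambda\|^2 .$$
Since $\|Z^kf_\Lambda\|_{L^\infty}\lesssim\Lambda^{1/2}\|f_\Lambda\|$, we deduce
$$\Big(\frac1R\sum_{k=0}^{R-1}\int_\R\rho\,|Z^kf_\Lambda|^3dz\Big)^{1/3}\lesssim\big(\Lambda^{-1/6}+R^{-1/3}\Lambda^{1/6}\big)\|f_\Lambda\| .$$
We sum over $\Lambda\gtrsim\la J\ra^{1/2}$, using $\|f_\Lambda\|\lesssim\min\big(\|f\|,\Lambda^{-1}\|H_z^{1/2}f\|\big)$.
\end{proof}

\subsection{The effect of one focusing}
In the rest of this section, $I=[-\pi/4,\pi/4]$. The operators
$$K_N:=N^{-2}S_N^{-1}H_yS_N=-\Delta_y+\sum_{j=1}^2\om_j^2(1+N^{-2}y_j)^2$$
converge on the common core $\mathscr S(\R^2)$ to $K_\infty=-\Delta_y+\om_1^2+\om_2^2$. Hence they converge in the strong resolvent sense, and $\chi(K_N)\to\chi(K_\infty)$ strongly for every bounded continuous $\chi$. We have $K_\infty\ge2$ and $\|\Pi_{\le N}S_N\psi\|\le\|\mathbf 1_{K_N\le1}\psi\|$, so that
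\begin{equation}\label{low}
\|\Pi_{\le N}S_N\psi\|\longrightarrow0\qquad\text{for all }\psi\in L^2(\R^3).
\end{equation}

\begin{lem}\label{lem-focus}
For $j=1,2,3$, let $f_N^j\in\HH^1(\R^2)$ satisfy $\|H_y^{1/2}f_N^j\|\lesssim N$ and $S_N^{-1}f_N^j\rightharpoonup g_j$ in $L^2$. Let $\varphi\in\mathscr S(\R^2)$, and set $F_N^j=e^{-itH_y}f_N^j$ and $\Phi_N=e^{-itH_y}S_N\varphi$. Then
$$\int_I\int_{\R^2}F_N^1\,\ov{F_N^2}\,F_N^3\,\ov{\Phi_N}\,dy\,dt\longrightarrow\la T(g_1,g_2,g_3),\varphi\ra .$$
\end{lem}

\begin{proof}
Fix $\sigma_0\ge1$, and consider first the region $|t|\le\sigma_0N^{-2}$. After the change of variables $(t,y)\mapsto(N^2t,N(y-Ny_*))$, the integral has the same form. The new time $\sigma$ ranges over $[-\sigma_0,\sigma_0]$, and the four functions become $e^{-i\sigma K_N}S_N^{-1}f_N^j$ and $e^{-i\sigma K_N}\varphi$. They are bounded in $H^1(\R^2)$, uniformly in $\sigma$.

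For each $\sigma$, the first three converge weakly to $e^{-i\sigma K_\infty}g_j$. By Rellich's theorem they converge in $L^4_{loc}$, so their product converges weakly in $L^{4/3}$. The fourth converges to $e^{-i\sigma K_\infty}\varphi$ in $L^2$, hence in $L^4$. The phases $e^{-i\sigma(\om_1^2+\om_2^2)}$ cancel. By dominated convergence, this part of the integral tends to the part $|\sigma|\le\sigma_0$ of the integral which defines $\la T(g_1,g_2,g_3),\varphi\ra$.

In the remaining region we use that $F_N^j$ is bounded in $L^4(I\times\R^2)$. Since $\|S_N\varphi\|_{L^1}\lesssim N^{-1}$, Mehler's formula and the Gagliardo--Nirenberg inequality give
$$\|\Phi_N(t)\|_{L^4}^4\lesssim\min\Big(\frac{N^{-2}}{|\sin(2\om_1t)\sin(2\om_2t)|},\,N^2\Big).$$
As $\om_1$ and $\om_2$ are coprime, the zeros of the denominator in $I\setminus\{0\}$ are simple. Therefore
$$\int_{\sigma_0N^{-2}\le|t|\le\pi/4}\|\Phi_N(t)\|_{L^4}^4\,dt\lesssim\sigma_0^{-1}+N^{-2}\log N .$$
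We let $N\to\infty$ and then $\sigma_0\to\infty$.
\end{proof}

\subsection{The weak limit: proof of Theorem~\ref{thm-lim}}
Fix a test function $\psi=\varphi(y)e_\ell(z)$ with $\varphi\in\mathcal D$, and let $c$ be given by Lemma~\ref{lem-avoid}. The constants below may depend on $\psi$ and on the bound~\eqref{bdd}, but not on $N$ or on the time. We set $t_k=k\pi/2$ and
$$F_N=N^s\Pi_{>cN}u_N,\qquad f_N=e^{itH}F_N,\qquad \Psi_N=e^{-itH}S_N\psi,\qquad \Phi_N=e^{-itH_y}S_N\varphi .$$
By~\eqref{bdd} and~\eqref{BV}, for all $k\ge1$,
\begin{equation}\label{f1}
\|f_N\|_{L^\infty(t_k+I;\HH^j)}+\|\partial_tf_N\|_{L^1(t_k+I;\HH^j)}\lesssim N^j,\qquad j=0,1 .
\end{equation}
By Lemma~\ref{lem-smooth},
\begin{equation}\label{f2}
\|f_N(t)-f_N(t')\|\lesssim\la t-t'\ra N^{-9/10},\qquad t,t'\ge0 .
\end{equation}
On a time interval of length $O(R)=O(N^{2/3})$, the function $f_N$ thus varies by $O(N^{-7/30})$. Finally, $w_N=S_N^{-1}\Pi_{>N}f_N$. So~\eqref{low} shows that
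\begin{equation}\label{f3}
S_N^{-1}f_N(t)-w_N(\tau)\rightharpoonup0,\qquad\text{uniformly in }t=\tfrac\pi2N^{2s}\tau\ge0 .
\end{equation}
\smallskip

$\bullet$ \emph{Step 1: removal of the low modes.} Let $u^\flat=\Pi_{\le cN}u_N$. We split $\R^3$ at $|y|=8cN$, and use Lemma~\ref{lem-avoid} with the bounds $\|u^\flat\|_{L^6}\lesssim1$ and $\|\Psi_N\|_{L^6}\lesssim N$. This gives
$$\|W\Psi_N\|+\|u^\flat\Psi_N\|_{L^1}+\|u^\flat\Psi_N\|_{L^{3/2}}=O(N^{-\infty}).$$
Each term of $|u_N|^2u_N-N^{-3s}|F_N|^2F_N$ contains one factor $u^\flat$ and two factors which are bounded in $L^6$. Hence $\alpha_N(t)=N^s\la u_N(t),\Psi_N(t)\ra$ satisfies
\begin{equation}\label{alpha}
\alpha_N=\la S_N^{-1}f_N,\psi\ra+O(N^{-\infty}),\qquad i\partial_t\alpha_N=N^{-2s}\big\la|F_N|^2F_N,\Psi_N\big\ra+O(N^{-\infty}).
\end{equation}
\smallskip

$\bullet$ \emph{Step 2: averaging over $R$ focusing times.} For $k_0\ge1$, define
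$$\mathcal A_N(k_0)=\frac1R\sum_{k=k_0}^{k_0+R-1}\int_{t_k+I}\big\la|F_N|^2F_N,\Psi_N\big\ra\,dt .$$
We claim that $\mathcal A_N(k_0)$ is bounded uniformly in $N$ and $k_0$, and that for any sequence $k_0=k_0(N)$,
\begin{equation}\label{claim}
S_N^{-1}f_N(t_{k_0})\rightharpoonup g\quad\Longrightarrow\quad\mathcal A_N(k_0)\longrightarrow\la\RR(g),\psi\ra .
\end{equation}

The operator $e^{-i\frac\pi2H_y}$ is the reflection $y_j\mapsto(-1)^{\om_j}y_j$, times a constant of modulus one. So it commutes with the cubic nonlinearity, and $\mathcal A_N(k_0)=\mathcal M(G)$, where
$$G_k(t)=Z^ke^{-itH}f_N(t_k+t),\qquad \mathcal M(G)=\frac1R\sum_{k=k_0}^{k_0+R-1}\int_I\big\la|G_k|^2G_k,Z^k\Psi_N\big\ra\,dt .$$
We have $|Z^k\Psi_N|=|\Phi_N||e_\ell|\lesssim|\Phi_N|\rho$. Hence the functional $\mathcal M$ is bounded and Lipschitz on bounded sets, uniformly in $N$ and $k_0$, for the seminorm
$$\tn G=\Big(\frac1R\sum_{k=k_0}^{k_0+R-1}\int_I\int_{\R^3}|\Phi_N(t,y)|\,\rho(z)\,|G_k(t,y,z)|^3\,dx\,dt\Big)^{1/3}.$$
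Let $\mathcal X=L^4(I\times\R^2_y;L^2_z)$. The function $\Phi_N$ is bounded in $L^4(I\times\R^2)$. By H\"older's inequality in $(t,y)$ and the Gagliardo--Nirenberg inequality in $z$, every family $G$ satisfies
\begin{equation}\label{GN}
\tn G\lesssim\sup_k\|G_k\|_{\mathcal X}^{5/6}\,\|H_z^{1/2}G_k\|_{\mathcal X}^{1/6}.
\end{equation}

We first freeze the profile. Let $f=f_N(t_{k_0})$ and $\wt G_k(t)=Z^ke^{-itH}f$. Then
$$G_k-\wt G_k=Z^ke^{-itH}\big(f_N(t_k+t)-f_N(t_k)\big)+Z^ke^{-itH}\big(f_N(t_k)-f\big).$$
The first term is $O(N^{-9/10})$ in $L^\infty_tL^2_yL^2_z$ by~\eqref{f2}. It is $O(1)$ in $L^3_tL^6_yL^2_z$ by~\eqref{stri}, \eqref{transfer} and~\eqref{f1}. By interpolation, it is $O(N^{-9/40})$ in $\mathcal X$. The second term is $O(N^{-7/30})$ in $\mathcal X$ by~\eqref{stri} and~\eqref{f2}, which is smaller. By~\eqref{stri}, \eqref{transfer} and~\eqref{f1} with $j=1$, we also have $\|H_z^{1/2}(G_k-\wt G_k)\|_{\mathcal X}\lesssim N$. Thus~\eqref{GN} gives
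\begin{equation}\label{freeze}
\tn{G-\wt G}\lesssim N^{-\frac3{16}+\frac16}=N^{-\frac1{48}} .
\end{equation}

We next remove the high axial modes. The superscripts $<J$ and $\ge J$ denote the projections onto the corresponding modes in $z$. For each $(t,y)$, we apply Lemma~\ref{lem-sample} to the function $(Z^{k_0}e^{-itH}f^{\ge J})(y,\cdot)$. H\"older's inequality in $(t,y)$, together with~\eqref{stri} and~\eqref{f1}, then gives
\begin{equation}\label{trunc}
\tn{\wt G^{\ge J}}\lesssim\la J\ra^{-\frac1{12}}+R^{-\frac13}N^{\frac16}=\la J\ra^{-\frac1{12}}+N^{-\frac1{18}} .
\end{equation}
With $J=0$, the bounds~\eqref{freeze} and~\eqref{trunc} show that $\mathcal A_N(k_0)$ is bounded. For general $J$ they give
\begin{equation}\label{approx}
\big|\mathcal A_N(k_0)-\mathcal M(\wt G^{<J})\big|\lesssim\la J\ra^{-\frac1{12}}+N^{-\frac1{48}} .
\end{equation}

Only finitely many modes are left. Write $f=\sum_jf^j(y)e_j(z)$ and $F^j=e^{-itH_y}f^j$. With $n=\ell_1-\ell_2+\ell_3-\ell$, we have
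$$\mathcal M(\wt G^{<J})=\sum_{\ell_1,\ell_2,\ell_3<J}\gamma_{\ell_1\ell_2\ell_3\ell}\Big(\frac1R\sum_{k=k_0}^{k_0+R-1}e^{-i\pi\om_3nk}\Big)\int_I\int_{\R^2}e^{-2i\om_3nt}F^{\ell_1}\ov{F^{\ell_2}}F^{\ell_3}\ov{\Phi_N}\,dy\,dt .$$
The integrals are bounded, by the Strichartz estimate. If $n\ne0$, the average in $k$ tends to $0$ uniformly in $k_0$, because $\om_3$ is irrational. If $n=0$, we apply Lemma~\ref{lem-focus}. We find $\mathcal M(\wt G^{<J})\to\la\RR(g^{<J}),\psi\ra$. Since $\RR$ is continuous on $L^2$, letting $J\to\infty$ in~\eqref{approx} proves~\eqref{claim}.\medskip

$\bullet$ \emph{Step 3: passage to the limit.} We cut $[\pi/4,\infty)$ into the windows $\bigcup_{k=k_0}^{k_0+R-1}(t_k+I)$, with $k_0=1,R+1,2R+1,\dots$ In the variable $\tau$, each window has length $RN^{-2s}\to0$. Let $a_N(\tau)$ be the step function equal to $\mathcal A_N(k_0)$ on the corresponding window, and to $0$ before the first one. We integrate~\eqref{alpha} over complete windows, treat the two end intervals by~\eqref{f2}, and use~\eqref{f3}. This gives
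\begin{equation}\label{int}
i\la w_N(\tau)-w_N(0),\psi\ra=\int_0^\tau a_N(\tau')\,d\tau'+o(1),
\end{equation}
locally uniformly in $\tau\ge0$.

The functions $a_N$ are uniformly bounded, $w_N$ is bounded in $L^\infty(\R_+;L^2)$, and a countable family of test functions $\psi$ spans a dense subspace of $L^2(\R^3)$. By~\eqref{int}, Ascoli's theorem and a diagonal argument, every subsequence has a further subsequence along which $w_N(\tau)\rightharpoonup w(\tau)$ for all $\tau\ge0$. The limit $w$ is bounded and weakly continuous.

Fix $\tau>0$, and let $k_0$ index the window which contains it. By~\eqref{f2} and~\eqref{f3}, we have $S_N^{-1}f_N(t_{k_0})\rightharpoonup w(\tau)$. So $a_N(\tau)\to\la\RR(w(\tau)),\psi\ra$ by~\eqref{claim}. Dominated convergence in~\eqref{int} and the density of the test functions yield
$$w(\tau)=\phi-i\int_0^\tau\RR\big(w(\tau')\big)\,d\tau'\qquad\text{in }L^2(\R^3).$$
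Thus $w$ is the unique solution of~\eqref{RS} with datum $\phi$, and the whole sequence converges.\qed

\section{Proof of Theorems~\ref{thm-main} and~\ref{thm-gen}}\label{Sect5}

\subsection{Dependence on the data and on the trap}\label{para-cont}
For fixed $t$, the map $(\om,W,u_0)\mapsto u(t)$ is continuous from $(0,\infty)^3\times\mathcal W\times\HH^1$ to $L^2$. Indeed, along a convergent sequence of parameters, the conservation laws bound the solutions in $L^\infty(\R;\HH^1)$, and the equation bounds their time derivatives in $L^\infty(\R;\HH^{-1})$. The solutions are therefore relatively compact in $\mathcal C([-|t|,|t|];L^2\cap L^4)$. Any limit point solves the limiting equation, and we conclude by uniqueness.

By Fatou's lemma, $\|u(t)\|_{\HH^s}$ is then a lower semicontinuous function of $(\om,W,u_0,s)$.

\subsection{Proof of Theorem~\ref{thm-main}}\label{para-main}
For each integer $M\ge1$, the set
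$$\mathcal B_M=\Big\{u_0\in\HH^s:\ \sup_{t\ge0}\|u(t)\|_{\HH^s}\le M\Big\}$$
is closed, by paragraph~\ref{para-cont}. Following the scheme of~\cite{Hani}, we show that its interior is empty.

Suppose that $\mathcal B_M$ contains the ball of centre $u_*$ and radius $\delta>0$. For $\phi\in\mathscr S(\R^3)$, dominated convergence gives
$$\lim_{N\to\infty}N^{-s}\|S_N\phi\|_{\HH^s}=\big\||D_y|^s\phi\big\|+|y_*|^s\|\phi\|\le(1+2^{s/2})\|\la D_y\ra^s\phi\| .$$
Let $\delta'=\delta/(2+2^{s/2})$, and take any $\phi\in\mathscr S(\R^3)$ with $\|\la D_y\ra^s\phi\|=\delta'$. For large $N$ as in~\eqref{NR}, the datum
$$u_N(0)=u_*+N^{-s}S_N\phi$$
belongs to $\mathcal B_M$, so~\eqref{bdd} holds. Define $w_N$ by~\eqref{wN}. We have $N^s\|\Pi_{>N}u_*\|\to0$, and with~\eqref{low} this shows that $w_N(0)\to\phi$ in $L^2$. Moreover, for all $\tau\ge0$,
$$\|\la D_y\ra^sw_N(\tau)\|\lesssim N^s\|\Pi_{>N}u_N(t)\|+\|H^{s/2}u_N(t)\|\le CM,$$
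where $C$ depends only on $s$ and $\om$. By Theorem~\ref{thm-lim} and weak lower semicontinuity, the solution of~\eqref{RS} with datum $\phi$ satisfies
$$\|\la D_y\ra^sw(\tau)\|\le\frac{CM}{\delta'}\|\la D_y\ra^s\phi\|,\qquad\tau\ge0 .$$
The symmetry $w\mapsto\lambda w(\lambda^2\tau)$ extends this bound to all Schwartz data, which contradicts Theorem~\ref{thm-infl}.

By Baire's theorem, the data whose forward orbit is unbounded in $\HH^s$ form a dense $G_\delta$ set. The same holds for backward orbits, by the symmetry $u(t)\mapsto\ov{u(-t)}$.\medskip

It remains to check that a forward orbit which is bounded in $H^s$ is also bounded in $\HH^s$. Let $\theta_j=\pi/(4\om_j)$. By~\eqref{heis}, we have $\||x_j|^sf\|=\om_j^{-s}\||D_j|^se^{-i\theta_jH}f\|$. Let $s'=\max(1,s-\frac12)<s$. Lemma~\ref{lem-smooth} and~\eqref{BV}, both at the regularity $s'$, give
$$\big\|u(t+\theta_j)-e^{-i\theta_jH}u(t)\big\|_{\HH^s}\lesssim\|u(t)\|_{\HH^{s'}}\lesssim\|u(t)\|_{\HH^s}^{s'/s}.$$
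Hence, for all $t\ge0$,
$$\|u(t)\|_{\HH^s}\lesssim\sup_{t'\ge0}\|u(t')\|_{H^s}+\|u(t)\|_{\HH^s}^{s'/s},$$
which gives the required bound. The norms are locally bounded in time. So~\eqref{growth} holds exactly on the intersection of the two dense $G_\delta$ sets above.\qed

\subsection{Proof of Theorem~\ref{thm-gen}}
Let $\mathcal P$ be either $(0,\infty)^3\times\{0\}$ or $(0,\infty)^3\times\mathcal W$. It is a Baire space. The subset $\mathcal P_0$ of the traps which satisfy Assumption~\ref{ass} is dense in $\mathcal P$, because $\mathcal C_c^\infty$ is dense in $\mathcal W$.

Let $(\phi_i)$ be a dense sequence in $\mathscr S(\R^3)$. For $n\ge2$, let $\mathcal O_{i,n}$ be the set of $(\om,W,s)\in\mathcal P\times(1,\infty)$ for which there exist $u_0\in\mathscr S(\R^3)$ and $t>0$ with
$$\|u_0-\phi_i\|_{\HH^s}<\frac1n,\qquad\|u(t)\|_{\HH^s}>n .$$
This set is open, by paragraph~\ref{para-cont}. It contains $\mathcal P_0\times(1,\infty)$, by Theorem~\ref{thm-main}, lower semicontinuity and the density of $\mathscr S$ in $\HH^s$. Since the interval $[1+1/n,n]$ is compact, the set
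$$\Omega_{i,n}=\big\{(\om,W)\in\mathcal P:\ (\om,W,s)\in\mathcal O_{i,n}\text{ for all }s\in[1+1/n,n]\big\}$$
is open, and it contains $\mathcal P_0$. Hence $\Omega=\bigcap_{i,n}\Omega_{i,n}$ is a dense $G_\delta$ subset of $\mathcal P$.

Let $(\om,W)\in\Omega$ and $s>1$. No $\phi_i$ is an interior point of $\mathcal B_M$, so all the sets $\mathcal B_M$ are nowhere dense. As before, the orbits which are unbounded in $\HH^s$ in both time directions form a dense $G_\delta$ set.

We finally pass from $\HH^s$ to $H^s$. In case $(i)$, the end of paragraph~\ref{para-main} applies unchanged, since Lemma~\ref{lem-smooth} uses no arithmetic property of $\om$. In case $(ii)$, fix $\eps\in(0,1)$. We write $W=W_0+W_1$, where $W_0\in\mathcal C_c^\infty$ and $W_1$ is small in $\mathcal W$. The linear flow of $H+W_1$ need not be close to that of $H$ in operator norm, so we argue with moments. Lemma~\ref{lem-moment} states that $\sup_{t\ge0}\|u(t)\|_{H^s}<\infty$ implies $\sup_{t\ge0}\|u(t)\|_{\HH^s}<\infty$ for every $\om$ and every $W\in\mathcal W$. This completes the proof.\qed

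\appendix
\section{Some technical results}\label{app}

Bilinear estimates of the following type are known for the isotropic oscillator~\cite{BPT,PTV,SZZ}. We give a direct proof, valid for all frequencies.

\begin{lem}\label{lem-bil}
Let $\om\in(0,\infty)^3$, let $\eps>0$ and let $I$ be a bounded interval. If $N\ge1$ and $f=\Pi_{>N}f$, then
$$\big\|e^{-itH}f\;e^{-itH}g\big\|_{L^2(I\times\R^3)}\le C(\om,\eps,|I|)\,N^{-1/2+\eps}\,\|f\|\,\|g\|_{\HH^1}.$$
\end{lem}

\begin{proof}
We begin in one dimension, with $H_0=-\partial_x^2+x^2$. Let $n_0\ge1$. Suppose that $f$ contains only modes $h_n$ with $n\ge n_0$, and $g$ only modes with $n\le n_0/4$. We claim that
\begin{equation}\label{bil1}
\big\|e^{-itH_0}f\;e^{-itH_0}g\big\|_{L^2([0,\pi]\times\R)}^2\lesssim n_0^{-1/2}\|f\|^2\|g\|^2 .
\end{equation}
In the variables $X=(x+x')/\sqrt2$ and $Y=(x-x')/\sqrt2$, write $F=f(x)g(x')=\sum_nF_n(X)h_n(Y)$. The product in~\eqref{bil1} is the trace on $Y=0$ of the evolution of $F$ under the two-dimensional oscillator. By orthogonality in time, the left side of~\eqref{bil1} is a constant times
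$$\sum_nh_n(0)^2\|F_n\|^2\lesssim\sum_n\frac{\|F_n\|^2}{\sqrt{n+1}}\le\|F\|\Big(\sum_n\frac{\|F_n\|^2}{n+1}\Big)^{1/2}.$$
Let $ah_n=\sqrt n\,h_{n-1}$ and $bh_n=h_{n+1}/\sqrt{n+1}$, so that $ab=1$. The annihilation operator in $Y$ is $a_Y=(a\otimes1-1\otimes a)/\sqrt2$. A telescoping sum shows that
$$F=a_YG,\qquad G=\sqrt2\sum_{k\ge0}b^{k+1}f\otimes a^kg,\qquad \|G\|\lesssim\sum_{k\ge0}2^{-k}n_0^{-1/2}\|f\|\|g\| .$$
Thus $F_n=\sqrt{n+1}\,G_{n+1}$ and $\sum_n\|F_n\|^2/(n+1)\le\|G\|^2$. This proves~\eqref{bil1}.

In three dimensions, write $g=\sum g_\Lambda$ over dyadic $\Lambda\ge1$, with $g_\Lambda=\Pi_{\le\Lambda}g_\Lambda$ and $\|g_\Lambda\|\lesssim\Lambda^{-1}\|g\|_{\HH^1}$. Let $c>0$ be small.

If $\Lambda\ge cN$, we use the inequality $\|G\|_{L^\infty}^2\lesssim\|G\|_{L^6}\|\nabla G\|_{L^6}$. We apply the endpoint Strichartz estimate to $g_\Lambda$, $x_jg_\Lambda$ and $D_jg_\Lambda$, and get $\|e^{-itH}g_\Lambda\|_{L^2_tL^\infty_x}\lesssim\Lambda^{1/2}\|g_\Lambda\|$. These terms contribute $O(N^{-1/2})\|f\|\|g\|_{\HH^1}$ in total.

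If $\Lambda<cN$, we split $f$ into three orthogonal pieces. On each of them, one of the one-dimensional oscillators exceeds $N^2/3$; say it is the oscillator in $x_1$. Agmon's inequality in $x'=(x_2,x_3)$ gives
$$\|e^{-itH}g_\Lambda(x_1,\cdot)\|_{L^\infty_{x'}}\lesssim\Lambda\|e^{-itH}g_\Lambda(x_1,\cdot)\|_{L^2_{x'}} .$$
We expand both $L^2_{x'}$ norms in the eigenbasis of the oscillator in $x'$. To each pair of coefficients we apply~\eqref{bil1}, rescaled, with $n_0$ of order $N^2$. We obtain the bound $C\Lambda N^{-1/2}\|f\|\|g_\Lambda\|$. There are $O(\log N)$ such terms, and the lemma follows.
\end{proof}

The next lemma compares the two Sobolev norms when $W$ is not compactly supported.

\begin{lem}\label{lem-moment}
Let $\om\in(0,\infty)^3$, $W\in\mathcal W$ and $s>1$. Let $u\in\mathcal C(\R;\HH^s)$ solve~\eqref{GP}. If $u$ is bounded in $H^s$ for $t\ge0$, then it is bounded in $\HH^s$ for $t\ge0$.
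\end{lem}

\begin{proof}
Let $V=\sum_j\om_j^2x_j^2+W$ and $m(t)=\|\la x\ra^su(t)\|^2$. We use the weighted interpolation inequality
\begin{equation}\label{wint}
\|\la x\ra^{s-\alpha}u\|_{H^\alpha}\lesssim\|\la x\ra^su\|^{1-\alpha/s}\|u\|_{H^s}^{\alpha/s},\qquad0\le\alpha\le s,
\end{equation}
see~\cite[Lemma~4]{NP}. With $a=\la x\ra^{2s}$, the virial identity reads
$$m''=4\Re\int\nabla^2a(\nabla u,\nabla\ov u)-\int\Delta^2a\,|u|^2+\int\Delta a\,|u|^4-2\int\nabla a\cdot\nabla V\,|u|^2 .$$
It is obtained with the weight $a(x)\chi(\eps x)$, where $\chi$ is a cutoff function, by letting $\eps\to0$; the bounds below justify the limit. By~\eqref{wint} with $\alpha=1$, the first two terms are $O(m^{1-1/s})$. So is the third one, since
$$\int\la x\ra^{2s-2}|u|^4\le\|\la x\ra^{s-1}u\|_{L^4}^2\|u\|_{L^4}^2\lesssim\|\la x\ra^{s-1}u\|_{H^1}^2 .$$
Moreover $c\la x\ra^2-C\le x\cdot\nabla V\le C\la x\ra^2$. By Young's inequality, there are $k,C_0>0$ such that
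$$m''+k^2m\le C_0,\qquad t\ge0 .$$
We multiply by $\sin k(t-t_0)$ and integrate over $[t_0,t_0+\pi/k]$. This gives $m(t_0)+m(t_0+\pi/k)\le2C_0/k^2$ for all $t_0\ge0$. Since $m\ge0$, it is bounded.
\end{proof}

We end with the coupling coefficients used in Section~\ref{Sect3}.

\begin{lem}\label{lem-herm}
As $L\to\infty$,
$$\gamma_{00LL}\sim\frac{\om_3^{1/2}}{\pi\sqrt{2L}},\qquad \gamma_{L,0,L,2L}=O(2^{-L}),\qquad L^{1/2}\gamma_{LLLL}\longrightarrow+\infty .$$
\end{lem}

\begin{proof}
By scaling, we may take $\om_3=1$. Let $a+b+c$ be even and set $2p=a+b+c+1$. Formula 7.375.1 of~\cite{GR}, written for normalized Hermite functions, is
$$\int_\R h_0h_ah_bh_c\,dz=\frac{\Gamma(p-a)\,\Gamma(p-b)\,\Gamma(p-c)}{\pi^2\sqrt{2\,a!\,b!\,c!}},$$
where $\Gamma$ now denotes Euler's function. We take $(a,b,c)=(L,L,0)$ and $(L,L,2L)$, and Stirling's formula gives the first two claims.

The probability densities $\varrho_L(z)=\sqrt{2L}\,h_L(\sqrt{2L}\,z)^2$ converge weakly to the arcsine law $\pi^{-1}(1-z^2)^{-1/2}\mathbf 1_{|z|<1}$. This is the classical limit for the harmonic oscillator. The limit is not in $L^2$, so no subsequence of $(\varrho_L)$ is bounded in $L^2$. Since $\|\varrho_L\|^2=\sqrt{2L}\,\gamma_{LLLL}$, the last claim follows.
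\end{proof}

\end{document}
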